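# Unitary representations of $U(p,q)$ and $Sp(p,q)$ and the theta correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Vogan's conjecture that an irreducible unitary representation of $U(p,q)$ whose infinitesimal character is a weight translate of $\rho$ is a weakly fair $A_{\mathfrak q}(\lambda)$. For $U(p,q)$ and $Sp(p,q)$, with arbitrary infinitesimal character, we also prove a converse to the going-up theorem for theta lifts: a unitary representation comes from a smaller group as soon as its Langlands parameter contains one of the characters produced by going up a Witt tower. Both results rest on an isotropic submodule of a unitarily induced representation, constructed from theta lifts of the trivial representation.

## 1. Introduction

Theta lifting is a main source of singular unitary representations of classical groups. J.-S. Li [18] proved that in the stable range it preserves unitarity and yields all unitary representations of low rank. Explicit descriptions of the correspondence, such as [19] and [4] for the quaternionic pairs, give the Langlands parameters of the lifts. This paper treats the converse questions outside the stable range: which parameters are unitary, and when does unitarity force a representation to be a lift? For $U(p,q)$ we answer the first question completely at integral infinitesimal character (Theorem B).

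Let $D$ be $\mathbb C$ or $\mathbb H$, and let $V$ be a Hermitian space over $D$ of dimension $n=p+q$. Its isometry group $G=U(V)$ is $U(p,q)$ or $Sp(p,q)$. Representations are Casselman–Wallach representations, and $\times,\rtimes$ denote normalized parabolic induction. An irreducible representation of $G$ is a *theta lift from dimension $n'$* if it is a quotient of the oscillator representation $\omega_{V,V'}$ for some skew-Hermitian space $V'$ of dimension $n'$. The other member of the dual pair is then $U(r,s)$ with $r+s=n'$, or $O^*(2n')$.

We write the irreducible representations of $D^\times$ as $\tau(A,B)$, with $A+B\in\mathbb Z$.

- For $D=\mathbb C$, $\tau(A,B)$ is the character $z^A\bar z^{-B}$. It is *integral* if $A,B\in\mathbb Z+\frac{n-1}2$.
- For $D=\mathbb H$, $\tau(A,B)$ has dimension $A+B\ge1$ and infinitesimal character $(A,-B)$. In the notation of [4] its parameters are $\mu=A+B$ and $\nu=A-B$.

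The *exponent* of $\tau(A,B)$ is $\operatorname{Re}(A-B)/2$. An irreducible $\Pi$ is the Langlands quotient of $\delta_1\times\dots\times\delta_l\rtimes\sigma_0$, where $\sigma_0$ is tempered and the $\delta_i$ are representations of $D^\times$ with positive exponents. We call the $\delta_i$ the *Langlands factors* of $\Pi$.

The conjecture proved in Theorem B is due to Vogan and is stated in [27, Conjecture 1.1]. Salamanca-Riba [24] proved it for regular infinitesimal character. Wong and Zhang [30], and Davis and Mason-Brown [7], proved related bounds on the infinitesimal characters of unitary representations. Arthur packets are known to be unitary [2], and Theorem B is a converse for $U(p,q)$. The closest earlier result is the $p$-adic theorem of Atobe and Mínguez [3] for split $SO(2n+1)$ and $Sp(2n)$; see [9] for a comparison of real and $p$-adic packets. We take from [3] and from Tadić [26] the idea of testing unitarity by inducing with a unitary representation of a general linear group. Our proof uses no $p$-adic result.

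In §2 we study the Langlands factors that dominate a given character. In §3 we recall the theta lifts of the trivial representation and the doubling integral. In §4 we construct the isotropic submodule. In §5 we deduce the following theorem.

**Theorem A.** *Let $\Pi$ be an irreducible unitary representation of $G$.*

1. *If $G=Sp(p,q)$ and $\Pi$ has the Langlands factor $\tau(m,1-m)$ for an integer $m\ge1$, then $m\le p+q$ and $\Pi$ is a theta lift from $O^*(2(p+q-m))$.*
2. *If $G=U(p,q)$ and $\Pi$ has an integral Langlands factor $\tau(A,B)$, then $A-B+1\le n$ and $\Pi$ is a theta lift from dimension $n-(A-B+1)$, for the splitting character $(z/\bar z)^{(A+B)/2}$.*

The factor in (1) has $(\mu,\nu)=(1,2m-1)$, and it is exactly the factor added by the going-up theorem [4, Theorem C]. Theorem A is a local counterpart of the Kudla–Rallis criterion [15], which detects global theta lifts by poles of $L$-functions. Unitarity is essential, as the finite-dimensional representations of $Sp(1,1)$ and $U(1,1)$ show.

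In §6 we combine the same construction with translation functors and prove the main result.

**Theorem B.** *Let $\Pi$ be an irreducible representation of $U(p,q)$ with infinitesimal character in $(\mathbb Z+\frac{n-1}2)^n$. The following are equivalent:*

1. *$\Pi$ is unitary;*
2. *$\Pi$ is a cohomologically induced module $A_{\mathfrak q}(\lambda)$ in the weakly fair range;*
3. *$\Pi$ belongs to an Arthur packet.*

The implication (2)⇒(1) is due to Vogan [28], and (2)⇔(3) to Mœglin and Renard [21]. We prove (1)⇒(2) in a form that applies to the whole unitary dual. Let $\Pi_{\rm int}$ be obtained from the Langlands data of $\Pi$ by deleting all non-integral characters of $\mathbb C^\times$, including the unitary ones in the tempered part.

**Theorem C.** *For every irreducible unitary representation $\Pi$ of $U(p,q)$, the representation $\Pi_{\rm int}$ is a weakly fair $A_{\mathfrak q}(\lambda)$. In particular it is unitary.*

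We do not determine the complementary series. We also do not prove an analogue of Theorem B for $Sp(p,q)$, or that the representation of the smaller group in Theorem A is unitary.

## 2. Langlands Parameters and Dominating Factors

Put $\tau(A,B)^\flat=\tau(B,A)$. The product $\tau(A,B)\times\tau(A',B')$ is irreducible unless $A-A'$ and $B'-B$ are nonzero integers of the same sign [25]. Its constituents other than the Langlands constituent arise from other pairings of the entries of the infinitesimal character. For $D=\mathbb C$ the only one is $\tau(A,B')\times\tau(A',B)$.

Fix a character $\tau=\tau(A,B)$ as in Theorem A. For $D=\mathbb H$ assume $m\ge2$; the case $m=1$ is treated in §5. We say that $\tau(A',B')$ *dominates* $\tau$ if $A'-A$ and $B-B'$ are non-negative integers.

For irreducible $\Pi$, let $e(\Pi)$ be the number of its Langlands factors that dominate $\tau$. It does not change under Hermitian duality. For a general representation $X$, let $e(X)$ be the maximum of $e$ over its constituents.

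Let $\tau^\flat\otimes\mathcal J(X)$ be the largest Hausdorff quotient on which $D^\times$ acts by $\tau^\flat$ of the normalized Jacquet module of $X$, taken along the stabilizer of an isotropic line.

**Lemma 2.1.**

1. *Let $\delta_1,\dots,\delta_r$ be the factors of $\Pi$ that dominate $\tau$, in order of decreasing exponent, and let $\sigma$ have the remaining Langlands data. Then $\Pi$ is the unique irreducible quotient of $\delta_1\times\dots\times\delta_r\rtimes\sigma$ and the unique irreducible submodule of $\delta_1^\flat\times\dots\times\delta_r^\flat\rtimes\sigma$.*
2. *If $\delta_1,\dots,\delta_r$ dominate $\tau$, then every irreducible quotient of $\delta_1\times\dots\times\delta_r\rtimes X$, and every irreducible submodule of $\delta_1^\flat\times\dots\times\delta_r^\flat\rtimes X$, has $e\ge r$.*
3. *The standard module of $\Pi$ has $e=e(\Pi)$. Hence $e(\delta\rtimes X)\le e(X)+1$, and $e(\delta\rtimes X)\le e(X)$ unless $\delta$ or $\delta^\flat$ dominates $\tau$.*
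4. *If $\sigma$ is irreducible and $e(\sigma)=0$, then $\tau\rtimes\sigma$ has exactly one constituent with $e=1$, namely its irreducible quotient.*
5. *In the situation of (4), $\mathcal J(\sigma)=0$ and $\mathcal J(\tau\rtimes\sigma)$ has length at most one.*

*Proof.* (1) Suppose $\delta$ dominates $\tau$, while $\delta'$ does not and has at least as large an exponent. Then $\delta'\times\delta$ is irreducible. So the dominating factors can be moved to the front of the standard module.

(2) An irreducible quotient is a quotient of $\eta\rtimes X_1$, with $\eta$ a constituent of $\delta_1\times\dots\times\delta_r$ and $X_1$ irreducible. Apply (1) to $X_1$. The quotient is then a quotient of $\eta'\rtimes\sigma$, where $e(\sigma)=0$ and $\eta'$ is a constituent of a product of $r+e(X_1)$ dominating factors. By its infinitesimal character, all Langlands factors of $\eta'$ dominate $\tau$. Now (1) gives $e=r+e(X_1)$. The statement on submodules is dual.

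(3) Restrict the standard representation of the $L$-parameter to $\mathbb C^\times$, obtaining $\bigoplus z^a\bar z^b$. The geometric parameter of [1] records the filtrations $F$ by $a$ and $\bar F$ by $b$ on the integral part. Then $e$ equals $\dim(F^A\cap\bar F^{-B})$ for $D=\mathbb C$, and $\frac12\dim(F^{m-1}\cap\bar F^{m-1})$ for $D=\mathbb H$. So $e$ is upper semicontinuous. The orbit of a standard module lies in the closure of the orbit of each of its constituents [1, Chapter 15]. This proves the first assertion. The second follows because reordering and reflecting the factors does not change composition factors.

(4) Let $S=\delta_1\times\dots\times\delta_l\rtimes\sigma_0$ be the standard module of $\sigma$. After a scalar normalization, the standard operator $\tau\rtimes S\to\tau^\flat\rtimes S$ is a composite of operators induced from
$$\tau\times\delta_i\to\delta_i\times\tau,\qquad \tau\rtimes\sigma_0\to\tau^\flat\rtimes\sigma_0,\qquad \delta_i\times\tau^\flat\to\tau^\flat\times\delta_i .$$
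Each is an isomorphism or a convergent operator whose image is the Langlands quotient.

For the first two types, the constituents of the cokernel have all exponents smaller than that of $\tau$. For the third type, write $\delta_i=\tau(A',B')$. Reducibility requires $A'>B$ and $B'<A$, and then no new pairing produces a factor $\delta$ such that $\delta$ or $\delta^\flat$ dominates $\tau$.

By (3), the induced operator $\tau\rtimes\sigma\to\tau^\flat\rtimes\sigma$ therefore has a cokernel with $e=0$. By (1), both the head and the socle of its image are the Langlands constituent. That constituent has multiplicity one, so the image is irreducible.

(5) The first assertion follows from (2). For the second, use the Bruhat filtration, which has three orbits. Normal derivatives along an orbit tensor the action of $D^\times$ with $\mathrm{Sym}(D\otimes_{\mathbb R}\mathbb C)$-type polynomial representations.

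The closed orbit thus contributes only positive exponents. A contribution of the middle orbit to $\tau^\flat$ would embed $\sigma$ in some $\delta^\flat\rtimes X$ with $\delta$ dominating $\tau$, contrary to (2). So $\mathcal J(\tau\rtimes\sigma)$ is a quotient of the contribution of the open orbit, which is $\sigma$. ∎

## 3. Local Theta Correspondence and Degenerate Principal Series

Let $|\cdot|$ be $z\bar z$ on $\mathbb C$ and the reduced norm on $\mathbb H$. We extend characters to $GL_a(D)$ through the determinant or the reduced norm. Define $\kappa$, $\chi$ and $s_j$ as follows.

| $D$ | $\kappa$ | $\chi$ | $s_j$ |
|---|---|---|---|
| $\mathbb C$ | $A-B+1$ | $(z/\bar z)^{(A+B)/2}$ | $j/2$ |
| $\mathbb H$ | $m$ | $1$ | $j+1/2$ |

Put $\eta_j=\chi|\cdot|^{s_j}$. Then $\tau$ is $\eta_{\kappa-1}$ on $GL_1(D)$. Let
$$u=\eta_0\ \text{ on } GL_{\kappa-2}(D),\qquad \xi=\eta_1\ \text{ on } GL_{\kappa-1}(D).$$
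The character $\xi$ is a quotient of $\tau\times u$ and a submodule of $u\times\tau$.

For $j\ge0$, let $I_N(j)=\eta_j\rtimes1$ be the Siegel degenerate principal series of $U(N,N)$ or $Sp(N,N)$. In the complex case we assume $N-j\equiv A+B\pmod 2$. Let $R_N(j)$ be the direct sum of the theta lifts of the trivial representations of the groups $U(V')$, over all $V'$ of dimension $N-j$. It is zero if $j>N$. The maps $\phi\mapsto\omega(g)\phi(0)$ realize it inside $\chi|\cdot|^{-s_j}\rtimes1$.

Restricting sections to one factor of the maximal compact subgroup identifies $I_N(j)$ with the smooth functions on $U(N)$ or $Sp(N)$. So its $K$-types have multiplicity one and are indexed by the irreducible representations of that factor. For $Sp(N)$ we label them by highest weights $\mu$. For $U(N)$ we label them by strictly decreasing sequences $x$, namely the infinitesimal character shifted by $-(A+B)/2$.

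The following is known: see [17] for $D=\mathbb C$ and [20, 31] for $D=\mathbb H$.

**Theorem 3.1.** *There is an exact sequence $0\to J_N(j)\to I_N(j)\to R_N(j)\to0$, and $J_N(0)=0$. The $K$-types of $R_N(j)$ are:*

- *for $D=\mathbb C$, those $x$ that contain all of $\frac{j-1}2,\frac{j-3}2,\dots,-\frac{j-1}2$;*
- *for $D=\mathbb H$, those $\mu$ with at most $N-j$ nonzero entries.*

**Lemma 3.2.** *For $j\ge1$, the image of $J_N(j)$ under restriction of sections $I_N(j)\to I_{N-1}(j+1)$ contains $J_{N-1}(j+1)$.*

*Proof.* It suffices to show that each label in $J_{N-1}(j+1)$ occurs in the restriction of a label in $J_N(j)$.

Let $D=\mathbb C$, and let $x'$ omit a value $c$ in the string $\frac j2,\dots,-\frac j2$. One of $c\pm\frac12$ lies in the string of length $j$. Both numbers lie in the same gap of $x'$. Choose $x$ interlacing $x'$ so that its entry in this gap is the other number.

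For $D=\mathbb H$, a weight of $Sp(N-1)$ with $l$ nonzero entries occurs in a weight of $Sp(N)$ with $\min(l+2,N)$ nonzero entries. If $l\ge N-j-1$, this number exceeds $N-j$. ∎

Let $\sigma$ be an irreducible representation of $G_0=U(V_0)$, with $\dim V_0=n_0$. Let $\eta$ be one of $u,\xi,\tau$, say $\eta_j$ on $GL_a(D)$, and put $N=n_0+a$. Let $V_1$ be the sum of $V_0$ and $a$ hyperbolic planes.

The group $U(V_1)\times G_0$ acts on $I_N(j)$ through $U(V_1\oplus-V_0)$. We twist the action of $G_0$ by $\chi^{-1}\circ\det$. Integration over $G_0$ gives the doubling integral
$$Z_\eta:I_N(j)\,\hat\otimes\,\sigma\to\eta\rtimes\sigma,$$
defined by meromorphic continuation in the exponent of $\eta$ [14].

**Lemma 3.3.** *If $e(\sigma)=0$, then $Z_\eta$ has no pole, and it identifies $\eta\rtimes\sigma$ with the Hausdorff $G_0$-coinvariants of $I_N(j)\,\hat\otimes\,\sigma$.*

*Proof.* We use the filtration of Kudla and Rallis [16]. For Schwartz sections on the open orbit the integral is entire and identifies the coinvariants with $\eta\rtimes\sigma$. The leading Laurent coefficient at a pole would vanish on these sections. So both claims follow once we show that no nonzero $G_0$-invariant functional is supported on the boundary.

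A boundary stratum consists of the Lagrangians meeting $V_0$ in an isotropic subspace $E$ of a fixed dimension $t\ge1$. The subgroup $GL(E)\ltimes N_E$ of the stabilizer of $E$ fixes all such Lagrangians. After normalization by the modulus character, $GL(E)$ acts on the line bundle by the character with Langlands factors
$$\eta_{j+a+1},\ \eta_{j+a+3},\ \dots,\ \eta_{j+a+2t-1}.$$
Normal derivatives tensor this character with polynomial representations.

Here $j+a$ is $\kappa-2$ or $\kappa$, so all the resulting factors dominate $\tau$. A nonzero functional on the stratum would therefore embed $\sigma$ in some $\delta^\flat\rtimes X$ with $\delta$ dominating $\tau$. This contradicts Lemma 2.1(2). ∎

## 4. Parabolic Induction and an Isotropic Submodule

Assume $e(\sigma)=0$, put $N=n_0+\kappa-1$, and define the closed submodule
$$Q=\overline{Z_\xi(J_N(1)\,\hat\otimes\,\sigma)}\subset\xi\rtimes\sigma .$$
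By Lemma 3.3,
$$(\xi\rtimes\sigma)/Q\cong(R_N(1)\,\hat\otimes\,\sigma)_{G_0}.\tag{4.1}$$

**Proposition 4.1.** *Every constituent of $Q$ has $e=0$.*

*Proof.* Let $Y=u\rtimes\sigma$, of length $l$. By Lemma 2.1(3), $e(Y)=0$. Since $\xi\rtimes\sigma$ is a quotient of $\tau\rtimes Y$, it has at most $l$ constituents with $e=1$, by Lemma 2.1(4). By Lemma 2.1(5), $\mathcal J$ has length at most one on each of these and vanishes on the other constituents.

Restriction of Schwartz functions from $V'^N$ to $V'^{N-1}$ maps $R_N(1)$ onto $R_{N-1}(0)\cong I_{N-1}(0)$. This map factors through the Jacquet module for an isotropic line of $V_1$, and the normalized action of $D^\times$ on the target is $\chi|\cdot|^{-s_{\kappa-1}}=\tau^\flat$.

Composing with $Z_u$ and using (4.1), we obtain a surjection $\mathcal J((\xi\rtimes\sigma)/Q)\to Y$. The functor $\mathcal J$ is right exact. So $(\xi\rtimes\sigma)/Q$ already has $l$ constituents with $e=1$, and none is left for $Q$. ∎

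For $D=\mathbb C$, put $U=u$ and $\widetilde X=X$ for any representation $X$. For $D=\mathbb H$, put $U=u^{-1}\times u$ and $\widetilde X=u^{-1}\rtimes X$.

In the quaternionic case we need a fact from [23]. For $a\le b$, the normalized intertwining operator on the product of the characters $|\cdot|^x$ of $GL_a(\mathbb H)$ and $|\cdot|^y$ of $GL_b(\mathbb H)$ is invertible when $x-y$ is real and $|x-y|<b-a+2$. It follows that $U$ is a unitary complementary series representation, and that $u^{-1}\times\xi\cong\xi\times u^{-1}$.

So in both cases $U$ is unitary, and $\widetilde{\xi\rtimes X}$ is a quotient of $\tau\rtimes X'$ for some $X'$.

Let $\varrho$ be a product of factors dominating $\tau$, and let $\mathrm{pr}:\varrho\times\tau\rtimes X\to\Pi$ be a nonzero map. Define $\Psi$ as the composite
$$\varrho\rtimes\widetilde{\xi\rtimes X}\hookrightarrow\varrho\times U\times\tau\rtimes X\longrightarrow U\times\varrho\times\tau\rtimes X\xrightarrow{\ \mathrm{pr}\ }U\rtimes\Pi .\tag{4.2}$$
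The middle arrow is the standard intertwining operator. It converges because the exponents of $\varrho$ exceed all exponents of $U$.

Let $\mathrm{ev}:\xi\rtimes X\subset u\rtimes(\tau\rtimes X)\to\tau\rtimes X$ be evaluation at the identity. It is a restriction of sections to a closed submanifold, so it is surjective.

**Lemma 4.2.** *If $Q'\subset\xi\rtimes X$ is a submodule with $\mathrm{ev}(Q')=\tau\rtimes X$, then $\Psi(\varrho\rtimes\widetilde{Q'})\ne0$.*

*Proof.* Regard the elements of $\varrho\rtimes\widetilde{Q'}$ as sections over a Grassmannian of isotropic subspaces $E$. Let $E_0$ be the isotropic subspace on whose general linear group $U$ lives. The locally closed submanifold
$$\Omega=\{E: E\subset E_0^\perp,\ E\cap E_0=0\}$$
is an affine bundle over the isotropic Grassmannian of $E_0^\perp/E_0$.

Follow the middle arrow of (4.2) by evaluation at the identity. The resulting map restricts a section to $\Omega$, applies the surjection $\widetilde{Q'}\to U\,\hat\otimes\,(\tau\rtimes X)$ to its values, and integrates over the fibres. Every compactly supported smooth section on $\Omega$ extends to the Grassmannian. So the image is dense in $U\,\hat\otimes\,(\varrho\times\tau\rtimes X)$, and $\mathrm{pr}$ does not annihilate it. ∎

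Now let $\Pi$ be irreducible with Langlands factor $\tau$, and put $r=e(\Pi)$. By Lemma 2.1(1), $\Pi$ is the quotient of $\varrho\times\tau\rtimes\sigma$, where $\varrho$ has $r-1$ dominating factors and $e(\sigma)=0$. Form $\Psi$ with $X=\sigma$.

**Proposition 4.3.** *If $\Pi$ is Hermitian, then $\Psi(\varrho\rtimes\widetilde Q)$ is isotropic for the induced Hermitian form on $U\rtimes\Pi$.*

*Proof.* Pull the form back by $\Psi$. This gives a map from $M=\varrho\rtimes\widetilde{\xi\rtimes\sigma}$ to its Hermitian dual $M^h$. By Lemma 2.1(2), every irreducible quotient of $M$ has $e\ge r$. Hence so does every irreducible submodule of $M^h$.

On the other hand, every constituent of $\varrho\rtimes\widetilde Q$ has $e\le r-1$, by Proposition 4.1 and Lemma 2.1(3). So $\varrho\rtimes\widetilde Q$ maps to zero in $M^h$. ∎

We also need a surjective form of Kudla's induction principle (compare [4, §4]).

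**Lemma 4.4.** *Let $\Sigma$ be an irreducible representation of $U(V)$ that is a theta lift from dimension $\dim V-\kappa$. Let $\delta$ have positive exponent. Then every irreducible quotient of $\delta\rtimes\Sigma$ is a theta lift from dimension $\dim V+2-\kappa$.*

*Proof.* Let $V_+$ and $V'_+$ be obtained by adding a hyperbolic plane to $V$ and $V'$. Use the mixed model $\omega_{V_+,V'_+}=\mathcal S(V_+)\,\hat\otimes\,\omega_{V_+,V'}$, and fix an isotropic vector $v$ in the added plane of $V_+$.

Evaluate at $va$, apply the restriction map $\omega_{V_+,V'}\to\omega_{V,V'}$, and integrate over $a\in D^\times$ against $\delta\chi^{-1}|\cdot|^{s_{\kappa+1}}$. The integral converges because this weight has positive exponent. It defines a $U(V_+)$-map
$$\omega_{V_+,V'_+}\otimes\mathbb C^{\dim\delta}\to\delta\rtimes\omega_{V,V'} .$$
The map is onto, because all compactly supported sections on the cone of nonzero isotropic vectors arise by restriction. Compose it with the surjection onto $\delta\rtimes\Sigma$. ∎

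## 5. A Converse to the Going-Up Theorem

*Proof of Theorem A.* Keep the notation of Proposition 4.3, and let $\Pi_1$ be the unique irreducible quotient of $\tau\rtimes\sigma$.

The form on $U\rtimes\Pi$ is definite, so $\Psi(\varrho\rtimes\widetilde Q)=0$. By Lemma 4.2, $\mathrm{ev}(Q)$ is a proper submodule of $\tau\rtimes\sigma$. It therefore maps to zero in $\Pi_1$.

By the definition of the integrals, $\mathrm{ev}\circ Z_\xi$ equals $Z_\tau$ composed with restriction of sections. Lemma 3.2, applied $\kappa-2$ times, gives
$$\mathrm{ev}(Q)\supset Z_\tau\big(J_{n_0+1}(\kappa-1)\,\hat\otimes\,\sigma\big).$$
Hence $\Pi_1$ is a quotient of $R_{n_0+1}(\kappa-1)\,\hat\otimes\,\sigma$.

Each summand of $R_{n_0+1}(\kappa-1)$ is a quotient of $\omega_{V_1,V'}\,\hat\otimes\,\omega_{-V_0,V'}$, where $\dim V_1=n_0+2$ and $\dim V'=n_0+2-\kappa$. So $\kappa\le n_0+2$, and $\Pi_1$ is a theta lift from dimension $n_0+2-\kappa$. Since $\Pi$ is a quotient of $\varrho\rtimes\Pi_1$, we can add the factors of $\varrho$ one at a time by Lemma 4.4.

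It remains to treat $D=\mathbb H$ and $m=1$. Parts (1) and (2) of Lemma 2.1, Lemma 3.3 for $\eta=\tau$, and Lemma 4.4 hold with the same proofs. In this case $J_{n_0+1}(0)=0$, so $\Pi_1$ is a quotient of $R_{n_0+1}(0)\,\hat\otimes\,\sigma$, and we conclude as before. ∎

## 6. Unitary Representations of $U(p,q)$

In this section $D=\mathbb C$. The entries of an infinitesimal character are called *letters*, and a letter is *integral* if it lies in $\mathbb Z+\frac{n-1}2$. A factor $\tau(A,B)$ contributes the letters $A$ and $B$. A *segment* $[B,A]$ is the decreasing sequence $(A,A-1,\dots,B)$.

### 6.1. Annihilators and words

For a sequence $\mathbf w\in\mathbb C^n$, let $L(\mathbf w)$ be the simple $\mathfrak{gl}_n$-module of highest weight $\mathbf w-\rho$. By Duflo's theorem [12], every irreducible representation has the same annihilator as some $L(\mathbf w)$. We call such a $\mathbf w$ a *word* of the representation.

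For a list $\psi$ of segments, let $\mathcal I_\psi$ be the annihilator of the corresponding scalar generalized Verma module. Then $U(\mathfrak g)/\mathcal I_\psi$ is the ring $\Gamma(\mathcal D_\psi)$ of global twisted differential operators on a partial flag variety [6]. The next lemma is known (compare [22]); we include the argument.

**Lemma 6.1.** *$\mathcal I_\psi L(\mathbf w)=0$ if and only if $\mathbf w$ is a shuffle of the segments of $\psi$.*

*Proof.* Translate the segments independently by a parameter $z$. The rings $\Gamma(\mathcal D_{\psi+z})$ are the fibres of one quotient of $U(\mathfrak g)\otimes\mathbb C[z]$. Let $\mathcal B$ be the quotient of $U(\mathfrak h)\otimes\mathbb C[z]$ by the Harish-Chandra projection of the defining ideal. Its points are the pairs $(\mathbf w,z)$ with $\mathcal I_{\psi+z}L(\mathbf w)=0$.

The ring $\operatorname{gr}\mathcal B/(z)$ is a quotient of the ring of functions on the intersection of $\mathfrak h$ with the Richardson orbit closure. By [8], that ring has dimension $n!/\prod_{\Delta\in\psi}|\Delta|!$. So $\mathcal B$ is generated over $\mathbb C[z]$ by that many elements.

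For generic $z$, the shuffles give exactly that many points, because non-integral simple reflections preserve annihilators. Hence $\mathcal B$ is free, and its spectrum is the closure of the generic shuffles. ∎

Let $\mathcal C_\psi$ be the category of representations whose constituents are killed by $\mathcal I_\psi$. We say that a representation *contains* certain segments if it lies in $\mathcal C_\psi$, where $\psi$ consists of those segments and singletons. Parabolic induction preserves this property, by induction in stages for generalized Verma modules.

**Lemma 6.2.** *Let $\Sigma\in\mathcal C_\psi$ be an irreducible submodule of $\tau(A_1,B_1)^\flat\times\dots\times\tau(A_r,B_r)^\flat\rtimes\sigma$, where $\sigma$ is irreducible with word $\mathbf w$. Then $(A_1,\dots,A_r,\mathbf w,B_r,\dots,B_1)$ is a shuffle of $\psi$.*

*Proof.* The inducing representation is a quotient of the Jacquet module of $\Sigma$. So it is killed by the projection of $\mathcal I_\psi$ to the enveloping algebra of the Levi factor. Projecting further to $U(\mathfrak h)$, we find that the Harish-Chandra projection of $\mathcal I_\psi$ vanishes at the displayed sequence. (The trivial representation of $U(1,1)$ checks the order.) A two-sided ideal with this property kills the simple highest weight module, and Lemma 6.1 applies. ∎

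**Lemma 6.3.** *In the notation of §4, $(\xi\rtimes\sigma)/Q$ contains the segment $[B,A]$.*

*Proof.* By (4.1), this module is killed by the annihilator of an oscillator representation with $\dim V'=n_1-\kappa$, where $n_1=\dim V_1$. That ideal does not depend on the signatures. After a twist by a character, it contains the Capelli minors of size $s=n_1-\kappa+1$ [11].

The principal minor with indices $i_1<\dots<i_s$ acts on the highest weight vector of $L(\mathbf w)$ by
$$\prod_{j=1}^s\big(w_{i_j}-A+i_j-j\big).$$
Read $\mathbf w$ from the left, accepting the first $A$, then the next $A-1$, and so on. If $[B,A]$ is not a subsequence, then at least $s$ positions are rejected. The first $s$ rejected positions make every factor of the product nonzero. So $[B,A]$ is a subsequence of the word of every constituent. ∎

For a segment $v$, let $c_v(\mathbf w)$ be the largest number of disjoint subsequences of $\mathbf w$ equal to $v$.

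We decompose a word by a procedure modelled on the Mœglin–Waldspurger algorithm [32]. Take the first occurrence of the largest integral letter $A$, then the first $A-1$ after it, and so on for as long as possible. Remove this segment and repeat. We obtain segments $\Delta_j=[B_j,A_j]$ with $A_1\ge\dots\ge A_s$. The word is a shuffle of these segments and of its non-integral letters.

**Lemma 6.4.** *For every integral segment $v$, we have $c_v(\mathbf w)=\#\{j: v\subset\Delta_j\}$.*

*Proof.* The inequality $\ge$ is clear. For the other, it suffices to show that removing $\Delta_1$ lowers $c_v$ by at most one, and does not lower it unless $v\subset\Delta_1$.

Let $g(a)$ be the position of the letter $a$ of $\Delta_1$. Take $c$ disjoint copies of $v$. After uncrossing them, their positions satisfy $p_1(a)<\dots<p_c(a)$ for every $a\in v$.

If $g(a)\le p_i(a)$ and $a-1\in v$, then $g(a-1)$ exists and $g(a-1)\le p_i(a-1)$. In particular, if some copy meets $\Delta_1$, then $v\subset\Delta_1$.

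Suppose $v\subset\Delta_1$. Let $i(a)$ be the least $i$ with $g(a)\le p_i(a)$, or $c$ if there is none. Then $i(a-1)\le i(a)$. Delete $p_{i(a)}(a)$ for each $a$. The remaining positions, renumbered in order, form $c-1$ copies of $v$ that avoid $\Delta_1$. ∎

### 6.2. Translation of a segment

Let $\Delta=[B,A]$ be a segment of $\psi$ of length $k$, and assume that $A+1$ is not a letter of $\psi$. Let $\psi'$ be obtained by replacing $\Delta$ with $\Delta+1$. Let $T$ be the exact functor that tensors with $F=\wedge^kV^*$ and projects to the generalized infinitesimal character of $\psi$. Comparing letters shows that $T$ lowers exactly one letter of each value $B+1,\dots,A+1$.

**Lemma 6.5.**

1. *$T$ maps $\mathcal C_{\psi'}$ to $\mathcal C_\psi$, and takes irreducible representations to irreducible ones or to zero. Each irreducible object of $\mathcal C_\psi$ is $T\Pi'$ for a unique irreducible $\Pi'\in\mathcal C_{\psi'}$.*
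2. *Let $X\in\mathcal C_{\psi'}$, and let $\eta$ be a representation of a general linear group that does not contribute the letter $A+1$. Then $T(\eta\rtimes X)\cong\eta\rtimes TX$. This is natural in $\eta$ and $X$, and compatible with induction in stages and with induced Hermitian forms.*

*Proof.* (1) This is Vogan's translation argument [29]. A Levi constituent of $F$ lowers the bottom letters of each segment. To remove the letter $A+1$ it must lower all of $\Delta+1$, and then it lowers nothing else.

So the projector $\epsilon$ to the infinitesimal character of $\psi$ cuts out a single line bundle from the twisted bundle $\mathcal O(\psi')\otimes F$. Thus
$$\epsilon\big(\Gamma(\mathcal D_{\psi'})\otimes\operatorname{End}F\big)\epsilon=\Gamma(\mathcal D_\psi)=U(\mathfrak g)/\mathcal I_\psi,\qquad TX=\epsilon(X\otimes F).$$
The assertions are the standard properties of a Morita equivalence followed by multiplication by an idempotent.

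(2) Filter $F$ by submodules for the real parabolic subgroup. For $i<k$, every constituent of the tensor product of $X$ with the $i$-th exterior power retains the letter $A+1$. So only the graded piece $\eta\rtimes TX$ survives the projection. The filtration is self-dual for the Hermitian form on $F$, which gives the compatibility with forms. ∎

### 6.3. Splitting off a segment

Let $c$ be a real number that is not an integral letter. An irreducible or standard module is *split at $c$* if it has no integral Langlands factor $\tau(A,B)$ with $A>c>B$. This is a condition of the form $e=0$. By Lemma 2.1(3), the split standard modules and the split irreducible modules span the same subgroup of the Grothendieck group.

Write $X*Y$ for the Euler characteristic of cohomological induction from a Levi subgroup with two unitary factors, normalized to preserve letters. We use the following standard properties [13].

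- The product is associative and satisfies the projection formula.
- Up to sign, it commutes with parabolic induction in either factor.
- Limits of discrete series are products of characters of $U(1)$, taken in decreasing order.
- If $X$ and $Y$ are integral, with letters above and below $c$ respectively, then $*$ preserves standard modules and irreducible modules. Every integral one that is split at $c$ arises in this way.

Fix $\Delta=[B,A]$ of length $k$ and a large integer $d$. Now let $T$ denote the composite of $d$ functors of §6.2, moving $\Delta+d$ to $\Delta$. Choose cuts $c_-$ and $c_+$ just below and just above $\Delta+d$.

**Lemma 6.6.** *Let $Y$ be irreducible and contain $\Delta+d$, and suppose that all its other letters lie in $\Delta$. If $TY\ne0$, then $Y$ is split at $c_-$.*

*Proof.* The associated variety of $Y$ is the closure of a single orbit $\mathcal O$, and it equals that of $TY$. By Joseph's theorem [12], the number of Jordan blocks of $\mathcal O$ is the length of a longest strictly decreasing subsequence of a word. This length is at least $k$ for $Y$ and at most $k$ for $TY$. So $\mathcal O$ has exactly $k$ blocks.

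Translate $Y$ off the walls to a regular infinitesimal character. By [5] (see [27, §6]), the irreducible representations with associated variety $\overline{\mathcal O}$ correspond bijectively to the standard tableaux of its shape. The $\tau$-invariant is the descent set. So those that contain $\Delta+d$ correspond to the tableaux whose first column is $1,\dots,k$.

Their number equals the number of irreducible $Z$ with associated variety $\overline{\mathcal O'}$, where $\mathcal O'$ is obtained by deleting the first column of the signed diagram of $\mathcal O$.

Let $\chi_{\Delta+d}$ be the character with letters $\Delta+d$ of the unitary group whose signature is that of the deleted column. The modules $\chi_{\Delta+d}*Z$ are irreducible and distinct, and they contain $\Delta+d$. Their associated variety is $K_{\mathbb C}\cdot(\overline{\mathcal O'}+\mathfrak u\cap\mathfrak p)=\overline{\mathcal O}$, by [27, §5]. So they exhaust the set just counted. They are split at $c_-$, and translation back to the walls preserves this. ∎

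**Proposition 6.7.** *Let $\Pi'$ be irreducible and contain $\Delta+d$, with every other integral letter at most $A$ or larger than $c_+$. Suppose that $\Pi'$ is split at $c_+$ and that $T\Pi'\ne0$. Then either $\Pi'$ is split at $c_-$, or $T\Pi'$ has a Langlands factor dominating $\tau(A,B-1)$.*

*Proof.* First suppose that $\Pi'$ has a factor $\tau(A',B')$ with $A'\in\Delta+d$ and $B'<B$. Choose it maximal for domination. By Lemmas 2.1(1) and 6.2, some shuffle of $\Delta+d$ and singletons begins with $A'$. Since $A'$ occurs only once, $A'=A+d$.

So $\Pi'$ is a quotient of some $\tau(A+d,B')\rtimes X$. Each step of $T$ lowers the top letter of the moving segment and leaves $B'$ fixed. Hence $T\Pi'$ is a quotient of some $\tau(A,B')\rtimes X'$, and Lemma 2.1(2) gives the second alternative.

Now suppose that there is no such factor. Expand $\Pi'$ in standard modules. By Lemma 2.1(3), each of them is split at $c_+$ and has no such factor either. So each can be written, up to sign, as
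$$\eta\rtimes(X_0*X_1*X_2).$$
Here $X_0$ carries the integral letters above $c_+$. The factor $X_1$ carries $\Delta+d$, together with the letters paired with it in Langlands factors; all of the latter lie in $\Delta$. Finally $X_2$ is a limit of discrete series, and $\eta$ collects the remaining characters of $\mathbb C^\times$.

The symmetric group on the letters of $\Delta+d$ acts by coherent continuation, through the factor $X_1$. Its sign-isotypic part is spanned by the irreducible modules that contain $\Delta+d$. Apply the sign projector, which fixes $\Pi'$. This expresses $\Pi'$ as a rational combination of terms $\eta\rtimes(X_0*Y*X_2)$, with $Y$ as in Lemma 6.6.

As in Lemma 6.5(2), $T$ acts on such a term through $Y$. By Lemma 6.6, each term is therefore killed by $T$ or split at $c_-$. So $T\Pi'=TX$ for a virtual module $X$ that is split at $c_-$ and contains $\Delta+d$. By the uniqueness in Lemma 6.5(1), $\Pi'$ occurs in $X$. Hence it is split at $c_-$. ∎

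### 6.4. Proof of Theorems B and C

Theorem B follows from Theorem C, so let $\Pi$ be any irreducible unitary representation of $U(p,q)$. Let $\mathbf w$ be a word of $\Pi$, with segments $\Delta_1,\dots,\Delta_s$ as in Lemma 6.4.

Choose $d_1\gg d_2\gg\dots\gg d_s\gg0$. Let $\psi_j$ consist of
$$\Delta_1+d_1,\ \dots,\ \Delta_j+d_j,\ \Delta_{j+1},\ \dots,\ \Delta_s$$
and the non-integral letters. Let $c_j$ be a cut just below $\Delta_j+d_j$, and let $T_j$ move $\Delta_j+d_j$ to $\Delta_j$.

By Lemma 6.1, $\Pi\in\mathcal C_{\psi_0}$. Since $A_1\ge\dots\ge A_s$, Lemma 6.5 applies at every step. It gives unique irreducible representations $\Pi_j\in\mathcal C_{\psi_j}$ with $\Pi_0=\Pi$ and $T_j\Pi_j=\Pi_{j-1}$. They are Hermitian, by uniqueness.

**Claim.** *$\Pi_j$ is split at $c_1,\dots,c_j$.*

We argue by induction on $j$. The representation $\Pi_j$ is a constituent of the adjoint translate of $\Pi_{j-1}$. That translation does not move any letter above $c_{j-1}$. So $\Pi_j$ is split at $c_1,\dots,c_{j-1}$.

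Suppose it is not split at $c_j$. By Proposition 6.7, $\Pi_{j-1}$ has a Langlands factor $\tau=\tau(A,B)$ with $A\ge A_j$ and $B<B_j$. Since $\Pi_{j-1}$ is split at $c_{j-1}$, we have $A=A_j$. For $j=1$ this holds because $A_1$ is the largest integral letter.

Put $v=[B,A]$. By construction, $\Delta_j$ is the longest segment starting with $A_j$ in what remains of $\mathbf w$ at that stage. So no $\Delta_i$ with $i\ge j$ contains $v$, and Lemma 6.4 gives
$$c_v(\mathbf w)=\#\{i<j: v\subset\Delta_i\}.\tag{6.1}$$
We will produce one more copy of $v$.

Apply §4 to $\Pi_{j-1}$ and $\tau$, obtaining $\varrho$, $\sigma$, $Q$ and
$$\Psi:\varrho\times\xi\rtimes\sigma\to u\rtimes\Pi_{j-1}.$$
All letters of $\varrho$, $\xi$ and $u$ are at most $A$. By Lemmas 6.2 and 6.1, $\sigma$ contains the segments $\Delta_i+d_i$ for $i<j$.

Put $T=T_1\cdots T_{j-1}$. By Lemma 6.5(2), $T\Psi$ is the map (4.2) attached to the surjection $\varrho\times\tau\rtimes T\sigma\to\Pi$:
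$$T\Psi:\varrho\times\xi\rtimes T\sigma\to u\rtimes\Pi .$$
It is nonzero, by Lemma 4.2 with $Q'=\xi\rtimes T\sigma$.

By Proposition 4.3, $\Psi(\varrho\rtimes Q)$ is isotropic. Its translate is then isotropic in the unitary representation $u\rtimes\Pi$, so the translate is zero. Hence some constituent $\Sigma'$ of $\varrho\rtimes((\xi\rtimes\sigma)/Q)$ has a nonzero translate $\Sigma=T\Sigma'$ that is a constituent of $u\rtimes\Pi$.

By Lemma 6.3, $\Sigma'$ contains $v$. It also contains the segments $\Delta_i+d_i$ for $i<j$, which have no letter in common with $v$. By Lemmas 6.1 and 6.5(1), $\Sigma$ contains the list $\Delta_1,\dots,\Delta_{j-1},v$.

Since $u\rtimes\Pi$ is unitary, $\Sigma$ is a submodule of it. Now Lemma 6.2 shows that the sequence
$$(A-1,\dots,B+1,\ \mathbf w,\ A-1,\dots,B+1)$$
has $\Delta_1,\dots,\Delta_{j-1},v$ as disjoint subsequences. The letters $A$ and $B$ occur only in the middle part, so every copy of $v$ lies inside $\mathbf w$. Thus
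$$c_v(\mathbf w)\ge1+\#\{i<j:v\subset\Delta_i\},$$
which contradicts (6.1). The claim is proved.

Let $\eta$ be the product of the non-integral characters of $\Pi_s$, in order of decreasing exponent. Then $\Pi_s$ is a quotient of $\eta\rtimes(\Pi_s)_{\rm int}$.

The representation $(\Pi_s)_{\rm int}$ is split at every $c_j$, and by Lemma 6.2 it contains every $\Delta_j+d_j$. So it is a product of $s$ irreducible representations, the $j$-th of which has letters $\Delta_j+d_j$ and full $\tau$-invariant. These are characters:
$$(\Pi_s)_{\rm int}=\chi_{\Delta_1+d_1}*\dots*\chi_{\Delta_s+d_s}.$$
Apply $T_1\cdots T_s$. By Lemma 6.5, $\Pi$ is a quotient of $\eta\rtimes X$, where $X$ is irreducible with class $\chi_{\Delta_1}*\dots*\chi_{\Delta_s}$. Hence $\Pi_{\rm int}=X$.

Because $A_1\ge\dots\ge A_s$, this is a module $A_{\mathfrak q}(\lambda)$ in Trapa's mediocre range. That range is defined by the condition that $A_i\ge A_j$ or $B_i\ge B_j$ whenever $i<j$. By [27, §§3 and 9], every nonzero mediocre $A_{\mathfrak q}(\lambda)$ is isomorphic to a weakly fair one. ∎
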